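\documentclass[10pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\meas}{meas}

\title[Linear combinations of $L$-functions]{On the failure of the Riemann Hypothesis for linear combinations of $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

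\begin{abstract}
A linear combination of two or more $L$-functions is expected never to satisfy the Riemann Hypothesis. In general degree this was known only under unproved hypotheses of Ramanujan or Selberg orthogonality type. We prove it unconditionally, for the whole Selberg class and for all automorphic $L$-functions on $\mathrm{GL}_n$: every such combination has $\gg T$ zeros up to height $T$ in some half-plane $\sigma>\alpha$ with $\alpha>\frac12$. We also show that the real parts of the zeros are dense in an interval starting at $\frac12$, unless a positive proportion of the zeros stay away from the critical line. Finally, a linear combination of arbitrary Euler products which has polynomial growth and satisfies a zero density estimate is a single Euler product, up to an absolutely convergent factor.
\end{abstract}

\maketitle

\section{Introduction}

The belief that the Riemann Hypothesis depends on the Euler product goes back to Davenport and Heilbronn \cite{DH}, who found zeros of Hurwitz and Epstein zeta functions in the half-plane $\sigma>1$. Many of their examples are linear combinations of $L$-functions, and one expects \emph{every} non-trivial linear combination of $L$-functions to have many zeros off the critical line.

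Two methods have been used for this problem. The first works in $\sigma>1$. After the example of Conrey and Ghosh \cite{CG}, it was applied to all combinations of Dirichlet $L$-functions by Saias and Weingartner \cite{SW}. Booker and Thorne \cite{BT} extended it to automorphic $L$-functions under the Ramanujan conjecture; they remark that weaker hypotheses, known for $\mathrm{GL}_2$, would suffice. Righetti \cite{R1} treated Euler products with bounded coefficients at the primes which satisfy Selberg's orthogonality relations. In these cases the real parts of the zeros are dense in an interval $[1,1+\eta]$. Righetti \cite{R2} then showed that they need not be dense up to their least upper bound $\sigma^*$, contrary to a conjecture of Bombieri and Ghosh \cite{BG}, and that orthogonality still excludes isolated vertical lines of zeros.

The second method works inside the critical strip and rests on joint universality; see Kaczorowski and Kulas \cite{KK} for degree one, and Lee, Nakamura and Pa\'nkowski \cite{LNP} and Pa\'nkowski \cite{Pan} for the Selberg class. It requires a strong form of orthogonality, and it applies where the mean square of the $L$-functions is known to be bounded. The results of Lamzouri and Lee \cite{LL} near the critical line also assume orthogonality.

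In this paper we solve the problem with none of these hypotheses. For a Dirichlet series $F(s)=\sum_n a_F(n)n^{-s}$ we shall refer to the following properties.
\begin{enumerate}
\item[(I)] $\sum_n|a_F(n)|^2n^{-2\sigma}<\infty$ for every $\sigma>\frac12$.
\item[(II)] For large $\sigma$ we have $\log F(s)=\sum_n b_F(n)n^{-s}$, where $b_F(n)$ is supported on prime powers and $b_F(n)\ll n^\theta$ for some $\theta<\frac12$.
\item[(III)] For every $\alpha>\frac12$ there are $A$ and $t_0$ such that $F(s)$ continues holomorphically to the region $\sigma>\alpha$, $t>t_0$, and $|F(s)|\le t^A$ there.
\item[(IV)] The product of $F(s)$ with some non-zero polynomial is entire of finite order, and
\[
\Phi_F(s)=Q^s\prod_{j=1}^r\Gamma(\lambda_js+\mu_j)F(s)\qquad\text{satisfies}\qquad \Phi_F(s)=\omega\overline{\Phi_F(1-\bar s)},
\]
where $r\ge0$, $Q>0$, $\lambda_j>0$, $\re\mu_j>-\lambda_j/2$ and $|\omega|=1$.
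\end{enumerate}
Property (I) implies absolute convergence for $\sigma>1$. Properties (I) and (IV) imply (III), by the Phragm\'en--Lindel\"of principle.

We call $F(s)$ an \emph{$L$-function} if it satisfies (I), (II) and (IV). Every element of the Selberg class is an $L$-function in this sense, including the constant $1$. So is $L(s,\pi)$, for every unitary cuspidal automorphic representation $\pi$ of $\mathrm{GL}_n$ over any number field, and so is every product of $L$-functions (see Section \ref{sec:aut}).

Let $\cA$ be the ring of Dirichlet series which converge absolutely for $\sigma\ge\frac12$; it contains the constants and the Dirichlet polynomials. We study
\begin{equation}\label{eq:L}
L(s)=\sum_{j=1}^NP_j(s)F_j(s),\qquad N\ge2,\quad P_1,\dots,P_N\in\cA\setminus\{0\}.
\end{equation}
We write $N_L(\sigma_1,\sigma_2;T,H)$ for the number of zeros $\beta+i\gamma$ of $L(s)$ with $\sigma_1<\beta\le\sigma_2$ and $T<\gamma\le T+H$, counted with multiplicity. We omit $\sigma_2$ when it is $+\infty$. Throughout, $\eps\in(0,1]$ is arbitrary but fixed, $T$ is sufficiently large, and
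\[
T^\eps\le H\le T.
\]
Implied constants may depend on all the fixed data, but not on $T$ or $H$.

\begin{theorem}\label{thm:main}
Let $F_1(s),\dots,F_N(s)$ be distinct $L$-functions and let $L(s)$ be as in \eqref{eq:L}. Then $L(s)$ is not identically zero, and there exists $\alpha=\alpha(L)>\frac12$ such that
\[
N_L(\alpha;T,H)\gg H.
\]
\end{theorem}

\begin{remark}
Thus, in the complex vector space spanned by all $L$-functions, only the multiples of a single $L$-function can satisfy the Riemann Hypothesis, or even have $o(T)$ zeros in each half-plane $\sigma>\alpha>\frac12$. The order of magnitude is best possible, since $N_L(\alpha;T,T)\ll T$ whenever $L(s)$ has bounded mean square on every line $\sigma>\frac12$.
\end{remark}

Theorem \ref{thm:main} comes from a result on the location of the zeros which needs no functional equation. The role of orthogonality is played by the condition
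\begin{equation}\label{eq:div}
\sum_{n=1}^\infty\frac{|b_{F_i}(n)-b_{F_j}(n)|}{n^{\sigma_0}}=\infty\qquad\text{for at least one pair }i,j.
\end{equation}

\begin{theorem}\label{thm:strips}
Let $F_1(s),\dots,F_N(s)$ satisfy \textup{(I)} and \textup{(II)}. Suppose that the function \eqref{eq:L} satisfies \textup{(III)}, that none of its non-empty subsums vanishes identically, and that \eqref{eq:div} holds for some $\sigma_0\ge\frac12$. Then there exists $\eta>0$ such that, whenever $\frac12<\sigma_1<\sigma_2\le\sigma_0+\eta$,
\begin{equation}\label{eq:dich}
N_L(\sigma_1,\sigma_2;T,H)+\frac{N_L(\sigma_2;T,H)}{\log T}\gg H.
\end{equation}
In particular $N_L(\sigma_1;T,H)\gg H$.
\end{theorem}

\begin{remark}
Condition \eqref{eq:div} is sharp. If all the series in \eqref{eq:div} converge and $c_2,\dots,c_N$ are small, then $F_1+c_2F_2+\dots+c_NF_N$ has the same zeros as $F_1$ for $\sigma>\sigma_0$. Hence a general theorem on zeros in $\sigma>1$ would require \eqref{eq:div} with $\sigma_0=1$. To our knowledge this is open both in the Selberg class and for general $\mathrm{GL}_n$, and we do not prove it.
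\end{remark}

For automorphic $L$-functions over $\Q$ we obtain an explicit half-plane.

\begin{theorem}\label{thm:aut}
Let $\pi_1,\dots,\pi_m$ be pairwise non-isomorphic unitary cuspidal automorphic representations of $\mathrm{GL}_{n_i}$ over $\Q$, with $n_i\le n$. Let $P\in\cA[X_1,\dots,X_m]$ have at least two non-zero terms, and put $L(s)=P(L(s,\pi_1),\dots,L(s,\pi_m))$. Then Theorem \ref{thm:strips} applies to $L(s)$ with
\[
\sigma_0=\frac12+\frac1{n^2+1},
\]
so that $N_L(\sigma_0;T,H)\gg H$. More generally, one may take $\sigma_0=1-\theta$ if the Satake parameters at the unramified primes $p$ are bounded by $p^\theta$, where $0\le\theta<\frac12$.
\end{theorem}

The case $\theta=0$ is the theorem of Booker and Thorne. Concerning the density of the real parts we have the following consequence, in any degree.

\begin{corollary}\label{cor:dense}
Let $L(s)$, $\sigma_0$ and $\eta$ be as in Theorem \ref{thm:strips}. Then either the real parts of the zeros of $L(s)$ are dense in $[\frac12,\sigma_0+\eta]$, or $N_L(\alpha;T,T)\gg T\log T$ for some $\alpha>\frac12$.
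\end{corollary}

\begin{proof}
If they are not dense, there is a strip as in Theorem \ref{thm:strips} for which the first term of \eqref{eq:dich} is zero. Take $\alpha=\sigma_2$.
\end{proof}

We are not able to exclude the second alternative in general. For real combinations of $L$-functions with a common functional equation it is conjectured that almost all zeros lie on the critical line (see Bombieri and Hejhal \cite{BH}). By Corollary \ref{cor:dense}, this conjecture alone forces the remaining zeros to have dense real parts in $[\frac12,\sigma_0+\eta]$.

Our last result makes no assumption on the Euler products, apart from convergence in some half-plane.

\begin{theorem}\label{thm:converse}
Let $F_1(s),\dots,F_N(s)$ be somewhere convergent Dirichlet series with multiplicative coefficients, and let $L(s)\not\equiv0$ be a linear combination of them with Dirichlet polynomials as coefficients. Let $\alpha\in\R$. Suppose that $L(s)$ continues holomorphically to a region $\sigma>\alpha$, $t>t_0$, that it is $O(t^A)$ there, and that
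\[
N_L(\alpha;T,T)\ll T^{1-\kappa}\qquad\text{for some }\kappa>0.
\]
Then for every $\alpha_1>\alpha$ we have $L(s)=P(s)F(s)$, where $F(s)$ is one of the $F_j(s)$ with finitely many Euler factors removed, and $P(s)$ is a Dirichlet series which converges absolutely and has no zeros for $\sigma>\alpha_1$.
\end{theorem}

The proofs have two main steps. We first show that random twists of $L(s)$ have zeros (Sections \ref{sec:curves} and \ref{sec:twists}). The use of a topological argument here is due to Saias and Weingartner \cite{SW}, and the use of rearrangements of series goes back to Voronin. Without orthogonality the values of the $F_j(s)$ cannot be prescribed independently, but we can move their logarithms along a certain subspace, and this is enough.

We then pass from the twists to $L(s)$ itself (Section \ref{sec:limit}). Mean value theorems are not available. Instead we show that $L(s)$ is close to a short Dirichlet polynomial at almost every height where it has fewer than $c\log T$ zeros. That few zeros imply small growth is Backlund's principle (see \cite[Theorem 13.5]{Tit}, and Soundararajan and Thorner \cite{ST}). Stronger zero density hypotheses were used in place of mean values by Lee \cite{Lee} and Christ \cite{Chr}. The theorems are deduced in Section \ref{sec:proofs}.

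\section{Sums of closed curves}\label{sec:curves}

Let $\T$ be the unit circle and $\|\cdot\|$ the Euclidean norm. We need two classical facts from convex geometry.

\begin{theorem}[Shapley--Folkman, see \cite{Sta}]\label{thm:SF}
Let $E_1,\dots,E_m\subset\R^d$ be non-empty and compact. Every point of $\conv E_1+\dots+\conv E_m$ can be written as $x_1+\dots+x_m$, with $x_i\in\conv E_i$ for all $i$ and $x_i\in E_i$ for all but at most $d$ indices.
\end{theorem}

\begin{theorem}[Steinitz, see \cite{GS}]\label{thm:St}
Finitely many vectors in $\R^d$, of norm at most $1$ and with sum $0$, can be ordered so that every partial sum has norm at most $d$.
\end{theorem}

Suppose that for every prime $p$ we are given a power series
\begin{equation}\label{eq:gp}
g_p(z)=\sum_{k=1}^\infty v_{p,k}z^k,\qquad v_{p,k}\in\C^N,\quad \|v_{p,k}\|\ll p^{-k\lambda},
\end{equation}
with $\lambda>0$ fixed. Then
\[
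\delta(y)=\sup_{p>y}\,\max_{|z|\le1}\|g_p(z)\|\to0\qquad(y\to\infty).
\]
Since $g_p$ has mean zero on $\T$, we have $0\in\conv g_p(\T)$.

\begin{lemma}\label{lem:round}
Let $y<y'$ and $x\in\sum_{y<p\le y'}\conv g_p(\T)$, for instance $x=0$. Then there are $z_p\in\T$ such that $\|x-\sum_{y<p\le y'}g_p(z_p)\|\le4N\delta(y)$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:SF} with $d=2N$, and replace each exceptional summand by any point of the corresponding curve.
\end{proof}

Let $W$ be the space of complex linear forms $\ell$ on $\C^N$ such that $\sum_{p,k}|\ell(v_{p,k})|<\infty$, and put
\[
V=\{w\in\C^N\mid\ell(w)=0\text{ for every }\ell\in W\}.
\]
By duality, a linear form vanishes on $V$ if and only if it belongs to $W$.

\begin{proposition}\label{prop:path}
Let $w\in V$ and $\xi>0$. For every sufficiently large $y$ there are $y'>y$ and continuous functions $z_p:[0,1]\to\T$, $y<p\le y'$, such that
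\[
\Big\|\sum_{y<p\le y'}g_p(z_p(u))-uw\Big\|<\xi\qquad(0\le u\le1).
\]
\end{proposition}

\begin{proof}
For a linear form $\ell$ put $m_p(\ell)=\max_{z\in\T}\re\ell(g_p(z))$. The function $m_p(\ell)-\re\ell(g_p(z))$ is non-negative on $\T$, its mean is $m_p(\ell)$, and its $k$-th Fourier coefficient is $-\frac12\ell(v_{p,k})$ for $k\ge1$. Hence $|\ell(v_{p,k})|\le2m_p(\ell)$. On the other hand, $\sum_p\sum_{k>2/\lambda}\|v_{p,k}\|$ converges. Therefore
\begin{equation}\label{eq:support}
\sum_pm_p(\ell)=\infty\qquad\text{for every }\ell\notin W.
\end{equation}

The sets $\sum_{y<p\le y'}\conv g_p(\T)$ are convex and increase with $y'$, so their union $C_y$ is convex. Let $\Pi$ be the orthogonal projection onto $V$. We claim that $\Pi(C_y)=V$. Otherwise $\Pi(C_y)$ lies in a half-space of $V$. Thus there is a non-zero $v\in V$ such that $\re\langle x,v\rangle=\re\langle\Pi x,v\rangle$ is bounded above on $C_y$. The form $\langle\cdot,v\rangle$ does not vanish on $V$, so this contradicts \eqref{eq:support}.

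Choose $x\in C_y$ with $\Pi x=w$. If $e$ belongs to a fixed orthonormal basis of $V^\perp$, then $\langle\cdot,e\rangle\in W$, and so
\[
|\langle x,e\rangle|\le\sum_{p>y}\sum_{k\ge1}|\langle v_{p,k},e\rangle|=o(1).
\]
Here and in the rest of the proof $o(1)$ refers to $y\to\infty$. Hence $x=w+o(1)$. By Lemma \ref{lem:round} there are $y'>y$ and $z_p^0,z_p^1\in\T$ with
\[
\sum_{y<p\le y'}g_p(z_p^0)=o(1),\qquad\sum_{y<p\le y'}g_p(z_p^1)=w+o(1).
\]

We may assume that $(y,y']$ contains $m\ge1$ primes. The vectors $d_p=g_p(z_p^1)-g_p(z_p^0)$ have norm at most $2\delta(y)$, and their sum is $w'=w+o(1)$. In particular $\|w'/m\|\le2\delta(y)$. By Theorem \ref{thm:St}, applied to the vectors $d_p-w'/m$, we can list these primes as $q_1,\dots,q_m$ so that
\[
\Big\|d_{q_1}+\dots+d_{q_h}-\frac hmw'\Big\|\le8N\delta(y)\qquad(0\le h\le m).
\]
Let $z_{q_h}(u)$ move continuously on $\T$ from $z^0_{q_h}$ to $z^1_{q_h}$ while $\frac{h-1}m\le u\le\frac hm$, and let it be constant before and after. On each of these intervals both $\sum_pg_p(z_p(u))$ and $uw'$ vary by at most $2\delta(y)$. Therefore $\sum_pg_p(z_p(u))=uw+o(1)$ uniformly in $u$.
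\end{proof}

\section{On the distribution of Dirichlet series with few zeros}\label{sec:limit}

Let $\Omega=\prod_p\T$, with its Haar probability measure $\Prob$. We regard each $\chi\in\Omega$ as a completely multiplicative function. For a Dirichlet series $L(s)=\sum_na(n)n^{-s}$ we write
\[
L(s,\chi)=\sum_{n=1}^\infty\frac{a(n)\chi(n)}{n^s},\qquad L_X(s)=\sum_{n\le X}\frac{a(n)}{n^s}.
\]
If $K$ is a closed disc or rectangle, $\mathcal H(K)$ is the space of functions continuous on $K$ and holomorphic in its interior, with the maximum norm $\|\cdot\|_K$.

Suppose that $L(s)$ satisfies (I) and that $K$ lies in a half-plane $\sigma>\alpha$, with $\alpha>\frac12$. For a holomorphic $f$ we may bound $\|f\|_K^2$ by a constant times the integral of $|f|^2$ over a small neighbourhood of $K$. Hence orthogonality on $\Omega$ and the mean value theorem for Dirichlet polynomials \cite{MV} give, for $0\le Y\le X$,
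\begin{align}
\int_\Omega\|L_X(\cdot,\chi)-L_Y(\cdot,\chi)\|_K^2\,d\Prob&\ll\sum_{n>Y}\frac{|a(n)|^2}{n^{2\alpha}},\label{eq:mv1}\\
\frac1H\int_T^{T+H}\|L_X(\cdot+i\tau)-L_Y(\cdot+i\tau)\|_K^2\,d\tau&\ll\sum_{n>Y}\frac{|a(n)|^2}{n^{2\alpha}}\qquad(X\le H).\label{eq:mv2}
\end{align}
By \eqref{eq:mv1}, a subsequence of the $L_X(s,\chi)$ converges locally uniformly in $\sigma>\frac12$ for almost every $\chi$. So $L(s,\chi)$ almost surely continues holomorphically to $\sigma>\frac12$, and it is the limit of $L_X(s,\chi)$ in mean square in $\mathcal H(K)$.

\begin{lemma}\label{lem:few}
Let $\cR$ be an open rectangle, $D\subset\cR$ a closed disc, $K\subset\cR$ compact, and $A,M,\delta>0$. Then there is $c>0$ such that the following holds for all large $T$. Suppose that $f$ is holomorphic in $\cR$, that $|f|\le T^A$ in $\cR$, that $M^{-1}\le|f|\le M$ on $D$, and that $f$ has fewer than $c\log T$ zeros in $\cR$. Then $|f|\le T^\delta$ on $K$.
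\end{lemma}

\begin{proof}
Otherwise there are $T_k\to\infty$ and functions $f_k$ which satisfy the hypotheses with $T=T_k$ and $c=1/k$, but not the conclusion. The functions $u_k=\log|f_k|/\log T_k$ are subharmonic, are at most $A$, and tend to $0$ uniformly on $D$.

We use the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Hor}. It states that a sequence of subharmonic functions on a domain, which is bounded above and does not tend to $-\infty$ locally uniformly, has a subsequence converging in $L^1_{\rm loc}$ to a subharmonic function $u$. Moreover $\limsup_k\max_Ku_k\le\max_Ku$ along this subsequence.

In our case the measure $\Delta u_k$ has mass at most $2\pi/k$, so $u$ is harmonic. It vanishes on $D$, and hence on $\cR$. This contradicts $\max_Ku_k>\delta$.
\end{proof}

\begin{theorem}\label{thm:transfer}
Let $L(s)\not\equiv0$ satisfy \textup{(I)} and \textup{(III)}, let $\alpha>\frac12$, and let $K$ be a closed disc or rectangle in $\sigma>\alpha$. Then there is a constant $B$ such that, for every open set $U\subseteq\mathcal H(K)$, as $T\to\infty$,
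\[
\frac1H\meas\{\tau\in[T,T+H]\mid L(\cdot+i\tau)\in U\}\ge\Prob\big(L(\cdot,\chi)\in U\big)-B\,\frac{N_L(\alpha;T,H)}{H\log T}-o(1).
\]
\end{theorem}

\begin{proof}
Put $X=T^\eps$ and let $\tau$ be uniformly distributed in $[T,T+H]$. For fixed $Y$, the Kronecker--Weyl theorem shows that $L_Y(\cdot+i\tau)$ converges in distribution to $L_Y(\cdot,\chi)$. Letting $Y\to\infty$ in \eqref{eq:mv1} and \eqref{eq:mv2}, we deduce (see \cite[Theorem 3.2]{Bil}) that
\begin{equation}\label{eq:poly}
L_X(\cdot+i\tau)\longrightarrow L(\cdot,\chi)\qquad\text{in distribution in }\mathcal H(K).
\end{equation}

Let $a(n_0)$ be the first non-zero coefficient of $L(s)$. Fix $C\ge3$ such that $K$ lies in $\sigma<C$ and
\begin{equation}\label{eq:right}
|L(s)-a(n_0)n_0^{-s}|\le\tfrac12|a(n_0)|n_0^{-\sigma}\qquad(\sigma\ge C).
\end{equation}
Let $D$ be the disc $|s-C-1|\le\frac12$. Choose $R$ so that the rectangle $\cR=\{\alpha<\sigma<C+2,\ |t|<R\}$ contains $K\cup D$. Let $K'\subset\cR$ be a closed rectangle with $K\cup D$ in its interior. By the two-constants theorem there is $\nu\in(0,1)$ such that
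\begin{equation}\label{eq:two}
\|f\|_K\le\|f\|_D^{\nu}\,\|f\|_{K'}^{1-\nu}\qquad\text{for every }f\in\mathcal H(K').
\end{equation}
Put $\delta=\nu\eps/2$. By (III) and \eqref{eq:right} we may apply Lemma \ref{lem:few} to the functions $L(s+i\tau)$ and the compact set $K'$. Let $c$ be the resulting constant.

Call $\tau$ \emph{bad} if $L(s+i\tau)$ has at least $c\log T$ zeros in $\cR$. Each zero of $L(s)$ lies in $\cR+i\tau$ for a set of $\tau$ of measure at most $2R$. Allowing for the two ends of the interval, the bad $\tau$ have measure at most
\begin{equation}\label{eq:bad}
\frac{2R}{c\log T}N_L(\alpha;T,H)+2R.
\end{equation}

If $\tau$ is not bad, then $\|L(\cdot+i\tau)\|_{K'}\le T^\delta$. By \eqref{eq:mv2} with $Y=0$, we also have $\|L_X(\cdot+i\tau)\|_{K'}\le T^\delta$ outside a set of measure $O(HT^{-2\delta})$. Finally, for every $\tau$,
\[
\|L(\cdot+i\tau)-L_X(\cdot+i\tau)\|_D\le\sum_{n>X}\frac{|a(n)|}{n^3}\ll T^{-\eps}.
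\]
So by \eqref{eq:two}, apart from the bad $\tau$ and a set of measure $o(H)$,
\[
\|L(\cdot+i\tau)-L_X(\cdot+i\tau)\|_K\ll T^{-\nu\eps+\delta}=T^{-\delta}.
\]

Define $f_\tau=L_X(\cdot+i\tau)$ if $\tau$ is bad, and $f_\tau=L(\cdot+i\tau)$ otherwise. Then $f_\tau-L_X(\cdot+i\tau)\to0$ in probability, so $f_\tau$ converges in distribution to $L(\cdot,\chi)$ by \eqref{eq:poly}. Since $U$ is open, $f_\tau\in U$ with probability at least $\Prob(L(\cdot,\chi)\in U)-o(1)$. The result follows on removing the bad $\tau$ by means of \eqref{eq:bad}.
\end{proof}

\begin{corollary}\label{cor:transfer}
Let $L(s)\not\equiv0$ satisfy \textup{(I)} and \textup{(III)}, and let $\frac12<\sigma_1<\sigma_2$. If $L(s,\chi)$ has a zero in $\sigma_1<\sigma<\sigma_2$ with positive probability, then \eqref{eq:dich} holds.
\end{corollary}

\begin{proof}
There is a closed disc $K$ in the strip, of radius $r$ say, whose interior contains a zero of $L(s,\chi)$ with positive probability. Let $U$ be the set of non-zero $f\in\mathcal H(K)$ which vanish somewhere in the interior of $K$. This set is open by Hurwitz's theorem. No twist of $L(s)$ vanishes identically, so $\Prob(L(\cdot,\chi)\in U)>0$. The measure in Theorem \ref{thm:transfer} is at most $2rN_L(\sigma_1,\sigma_2;T,H)+O(1)$. We conclude by taking $\alpha=\sigma_1$, since
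\[
N_L(\sigma_1;T,H)=N_L(\sigma_1,\sigma_2;T,H)+N_L(\sigma_2;T,H).\qedhere
\]
\end{proof}

\begin{remark}
By Theorem \ref{thm:transfer} and the portmanteau theorem, the bound $N_L(\alpha;T,T)=o(T\log T)$ already implies that $L(\cdot+i\tau)$ converges in distribution to $L(\cdot,\chi)$ in $\sigma>\alpha$. This is Bagchi's limit theorem, on which the usual proofs of universality are based.
\end{remark}

\section{Zeros of twisted sums of Euler products}\label{sec:twists}

If $F(s)$ satisfies (II), we put $\log F_p(s)=\sum_{k\ge1}b_F(p^k)p^{-ks}$.

\begin{lemma}\label{lem:log}
Let $F(s)$ satisfy \textup{(II)}. Then $F(s)$ satisfies \textup{(I)} if and only if $\log F(s)$ does.
\end{lemma}

\begin{proof}
Fix $\sigma>\frac12$. By multiplicativity and Parseval's identity,
\begin{align*}
\sum_n\frac{|a_F(n)|^2}{n^{2\sigma}}&=\prod_p\Big(1+\int_\Omega|F_p(\sigma,\chi)-1|^2\,d\Prob\Big),\\
\sum_n\frac{|b_F(n)|^2}{n^{2\sigma}}&=\sum_p\int_\Omega|\log F_p(\sigma,\chi)|^2\,d\Prob.
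\end{align*}
By (II), $\log F_p(\sigma,\chi)\to0$ uniformly in $\chi$ as $p\to\infty$. Hence the two integrands are comparable for large $p$.
\end{proof}

Now let $F_1(s),\dots,F_N(s)$ satisfy (I) and (II), and let $L(s)$ be as in \eqref{eq:L}. Then $L(s)$ satisfies (I), because the convolution of an $\ell^1$ sequence with an $\ell^2$ sequence is in $\ell^2$. Fix $\sigma_0\ge\frac12$. We divide $\{1,\dots,N\}$ into classes by the equivalence relation
\[
i\sim j\iff\sum_n|b_{F_i}(n)-b_{F_j}(n)|n^{-\sigma_0}<\infty,
\]
and for each class $J$ we put $L^J(s)=\sum_{j\in J}P_j(s)F_j(s)$.

\begin{theorem}\label{thm:model}
Suppose that there are at least two classes and that no $L^J(s)$ vanishes identically. Then $L(s)\not\equiv0$, and there is $\eta>0$ with the following property: if $\sigma_0<\beta<\sigma_0+\eta$, then every neighbourhood of $\beta$ in $\C$ contains a zero of $L(s,\chi)$ with positive probability.
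\end{theorem}

\begin{proof}
We apply Section \ref{sec:curves} to
\[
g_p(z)=\Big(\sum_{k=1}^\infty\frac{b_{F_j}(p^k)}{p^{k\sigma_0}}z^k\Big)_{j=1,\dots,N},
\]
which satisfies \eqref{eq:gp} by (II). The form $w\mapsto w_i-w_j$ vanishes on $V$ exactly when $i\sim j$. Since $V$ is not a finite union of proper subspaces, we can fix $w\in V$ such that
\begin{equation}\label{eq:w}
w_i=w_j\iff i\sim j.
\end{equation}

\emph{Step 1: a base point.} Pick an index $j(J)$ in each class $J$. The Dirichlet series $R_J(s)=L^J(s)/F_{j(J)}(s)$ is non-zero, and it converges absolutely at $\sigma_0$ by the definition of the classes. The same is true of $\prod_JR_J(s)$. So $\prod_JR_J(\sigma_0,\chi)$ is a continuous function on $\Omega$ with a non-zero Fourier coefficient. Hence there are $y_0$ and values $\chi_0(p)$, $p\le y_0$, such that this function is non-zero at every $\chi$ taking these values.

Choose $y_0<y_1<y_2<\cdots$ tending to infinity with $\sum_k\delta(y_k)<\infty$. By Lemma \ref{lem:round} we can define $\chi_0$ at the remaining primes so that
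\[
\Big\|\sum_{y_k<p\le y_{k+1}}g_p(\chi_0(p))\Big\|\le4N\delta(y_k)\qquad(k\ge0).
\]
Then the limit
\[
v=\lim_{k\to\infty}\sum_{p\le y_k}g_p(\chi_0(p))\in\C^N
\]
exists. If $j\in J$, then $e^{v_j-v_{j(J)}}=(F_j/F_{j(J)})(\sigma_0,\chi_0)$ by absolute convergence. By \eqref{eq:w} we therefore have
\[
\varphi(z):=\sum_{j=1}^NP_j(\sigma_0,\chi_0)\,e^{v_j+zw_j}=\sum_JR_J(\sigma_0,\chi_0)\,e^{v_{j(J)}}e^{zw_{j(J)}}.
\]
The last sum has at least two terms, with non-zero coefficients and distinct exponents. So $\varphi(z)$ is not identically zero and is not of the form $e^{az+b}$. By Hadamard's factorization theorem it has a zero. Fix a square
\[
\mathcal S=\{z_1+hu+ihu'\mid0\le u,u'\le1\},\qquad h>0,
\]
which has a zero of $\varphi$ in its interior and none on its boundary. Then fix $\xi>0$ so small that
\begin{equation}\label{eq:rouche}
\Big|\sum_{j=1}^Nc_je^{x_j}-\varphi(z)\Big|<\min_{\partial\mathcal S}|\varphi|
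\end{equation}
whenever $z\in\mathcal S$, $\|x-v-zw\|\le7\xi$, and $|c_j-P_j(\sigma_0,\chi_0)|\le2\xi$ for every $j$.

\emph{Step 2: a family of twists.} Take $y=y_k$ so large that the following hold:
\begin{itemize}
\item $\|\sum_{p\le y}g_p(\chi_0(p))-v\|<\xi$ and $4N\delta(y)<\xi$;
\item $|P_j(\sigma_0,\chi)-P_j(\sigma_0,\chi_0)|<\xi$ for every $j$, whenever $\chi(p)=\chi_0(p)$ for all $p\le y$;
\item Proposition \ref{prop:path} applies from $y$ onwards to the vectors $z_1w$, $hw$ and $ihw$.
\end{itemize}
We apply the proposition to these three vectors on three consecutive ranges of primes, which together make up $(y,y']$. Let $z=z_1+hu+ihu'\in\mathcal S$. Put $\chi_z(p)=\chi_0(p)$ for $p\le y$, and on the three ranges let $\chi_z(p)$ be the point of the corresponding path at time $1$, $u$ and $u'$ respectively. Then $(\chi_z(p))_{p\le y'}$ depends continuously on $z$, and
\begin{equation}\label{eq:head}
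\Big\|\sum_{p\le y'}g_p(\chi_z(p))-v-zw\Big\|<4\xi\qquad(z\in\mathcal S).
\end{equation}

For $\beta>\sigma_0$ put $g_p^\beta(z)=g_p(p^{\sigma_0-\beta}z)$. Choose $\eta>0$ so that, for $\sigma_0<\beta<\sigma_0+\eta$, every $\chi\in\Omega$ and every $j$,
\begin{equation}\label{eq:shift}
\sum_{p\le y'}\|g_p^\beta(\chi(p))-g_p(\chi(p))\|<\xi,\qquad|P_j(\beta,\chi)-P_j(\sigma_0,\chi)|<\xi.
\end{equation}
We fix such a $\beta$, and note that $\beta>\frac12$.

\emph{Step 3: the large primes.} Write the elements of $\Omega$ as pairs $(\chi',\psi)$, where $\chi'$ consists of the coordinates $p\le y'$ and $\psi$ of the others. By Lemma \ref{lem:log}, the series $E_j(s)=\sum_{p>y'}\log F_{j,p}(s)$ satisfy (I). So for almost every $\psi$ all the $E_j(s,\psi)$ are holomorphic in $\sigma>\frac12$. For such $\psi$ and \emph{every} $\chi'$, the continuation of the twist of $L(s)$ to $\sigma>\frac12$ is
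\begin{equation}\label{eq:formula}
L(s,(\chi',\psi))=\sum_{j=1}^NP_j(s,(\chi',\psi))\exp\Big(\sum_{p\le y'}\log F_{j,p}(s,\chi')+E_j(s,\psi)\Big).
\end{equation}
It is continuous in $\chi'$, locally uniformly in $s$.

We claim that, with positive probability,
\begin{equation}\label{eq:tail}
\|(E_1(\beta,\psi),\dots,E_N(\beta,\psi))\|<2\xi.
\end{equation}
Indeed, if $y''$ is large, the contribution of the primes $p>y''$ has mean square less than $\xi^2/2$. So its norm is less than $\xi$ with probability at least $\frac12$. By Lemma \ref{lem:round} for the curves $g_p^\beta$, the contribution of the primes $y'<p\le y''$ has norm less than $\xi$ on a non-empty open set of the corresponding coordinates. The two events are independent, which proves the claim.

\emph{Step 4: the zero.} Fix $\psi$ satisfying \eqref{eq:formula} and \eqref{eq:tail}. By \eqref{eq:rouche}--\eqref{eq:tail}, the continuous function $z\mapsto L(\beta,(\chi_z,\psi))$ differs from $\varphi(z)$ on $\mathcal S$ by less than $\min_{\partial\mathcal S}|\varphi|$. In particular it does not vanish on $\partial\mathcal S$, so $L(s)\not\equiv0$. Moreover, along $\partial\mathcal S$ it has the same winding number about $0$ as $\varphi$, and this is positive. Hence it vanishes at some $z\in\mathcal S$.

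For this $z$, the function $s\mapsto L(s,(\chi_z,\psi))$ vanishes at $\beta$ and is not identically zero. By Hurwitz's theorem, $L(s,(\chi',\psi))$ has a zero in any prescribed neighbourhood of $\beta$ for all $\chi'$ close enough to $\chi_z$. These $\chi'$ form a set of positive measure. Since this holds for a set of $\psi$ of positive measure, Fubini's theorem completes the proof.
\end{proof}

\section{Dirichlet series with zeros off the critical line}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:strips}}
If \eqref{eq:div} holds at $\sigma_0$, then it holds at every point of $[\frac12,\sigma_0]$. No subsum vanishes identically, so Theorem \ref{thm:model} applies at each of these points. Let $\eta$ be the number it gives at $\sigma_0$, and let $\frac12<\sigma_1<\sigma_2\le\sigma_0+\eta$. We use Theorem \ref{thm:model} at the point $\min(\sigma_0,\sigma_1)$, with $\beta$ slightly larger than $\sigma_1$. It shows that $L(s,\chi)$ has a zero in $\sigma_1<\sigma<\sigma_2$ with positive probability. Corollary \ref{cor:transfer} now gives \eqref{eq:dich}.\qed

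\subsection{Proof of Theorem \ref{thm:main}}
The functional equation enters only through (III) and the next lemma. Its proof is the argument used by Murty and Murty \cite{MM} for strong multiplicity one.

\begin{lemma}\label{lem:mult}
If $F(s)$ and $G(s)$ are distinct $L$-functions, then $\sum_n|b_F(n)-b_G(n)|n^{-1/2}=\infty$.
\end{lemma}

\begin{proof}
Suppose that the series converges. Then $h(s)=\sum_n(b_F(n)-b_G(n))n^{-s}$ is bounded for $\sigma>\frac12$. Since $F/G=e^h$ there, the meromorphic function $F/G$ has no zeros or poles in $\sigma\ge\frac12$. The same is true of the gamma factors, because $\re\mu_j>-\lambda_j/2$. By the functional equations, $\Phi_F/\Phi_G$ has no zeros or poles in $\C$. It has finite order, so it is the exponential of a polynomial.

It follows that, for a sufficiently large $k\ge2$, the derivative $h^{(k)}(s)$ is a linear combination of functions $(\log\Gamma)^{(k)}(\lambda s+\mu)$. Hence $h^{(k)}(2+it)\to0$ as $t\to\infty$. But the mean square of $h^{(k)}(2+it)$ is $\sum_n|b_F(n)-b_G(n)|^2(\log n)^{2k}n^{-4}$. Therefore $F=G$, a contradiction.
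\end{proof}

By Lemma \ref{lem:mult}, every class for $\sigma_0=\frac12$ consists of a single index, and $P_jF_j\not\equiv0$ for each $j$. So Theorem \ref{thm:model} applies to every subsum of \eqref{eq:L} with at least two terms, and shows that it does not vanish identically. The function $L(s)$ satisfies (III), since the $F_j(s)$ do and the $P_j(s)$ are bounded for $\sigma\ge\frac12$. Thus Theorem \ref{thm:strips} applies with $\sigma_0=\frac12$, and we may take $\alpha=\frac12+\frac\eta2$.\qed

\subsection{Proof of Theorem \ref{thm:aut}}\label{sec:aut}
Let $\pi$ be a unitary cuspidal automorphic representation of $\mathrm{GL}_n$ over a number field. The continuation and functional equation of $L(s,\pi)$ are due to Godement and Jacquet \cite{GJ}. Every local factor, finite or infinite, is holomorphic and non-zero for $\sigma\ge\frac12$ (see \cite{JS,RS}). At an unramified prime ideal of norm $q$ the Satake parameters are bounded by $q^{\theta_n}$, where $\theta_n=\frac12-\frac1{n^2+1}$, by Luo, Rudnick and Sarnak \cite{LRS}. This gives (II) and (IV).

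The Euler product of $L(s,\pi\times\tilde\pi)$ converges absolutely for $\sigma>1$ \cite{JS}. Hence $\log L(s,\pi)$ satisfies (I), and so does $L(s,\pi)$ by Lemma \ref{lem:log}. The same lemma shows that a product of $L$-functions is an $L$-function.

Now let $\pi_1,\dots,\pi_m$ be as in the statement, and let $S$ be the set of primes at which one of them ramifies. The quotient of two different monomials of $P$ gives a function $\prod_iL(s,\pi_i)^{e_i}$, where the integers $e_i$ are not all zero. Let $b(n)$ be the coefficients of its logarithm. For $p\notin S$ we have $kb(p^k)=\sum_ie_iA_i(p^k)$, where $A_i(p^k)$ is the sum of the $k$-th powers of the Satake parameters of $\pi_i$ at $p$. Hence, for $\sigma>1$,
\[
\sum_{p\notin S}\sum_{k\ge1}\frac{k|b(p^k)|^2}{p^{k\sigma}}=\sum_{i,j}e_ie_j\log|L^S(\sigma,\pi_i\times\tilde\pi_j)|.
\]
At $s=1$ the partial Rankin--Selberg $L$-function on the right has a simple pole if $i=j$, and is finite and non-zero if $i\ne j$ (Jacquet and Shalika \cite{JS}, Shahidi \cite{Sha}). So both sides tend to infinity as $\sigma\to1^+$. Since $k|b(p^k)|\ll p^{k\theta}$, we obtain $\sum_n|b(n)|n^{\theta-1}=\infty$.

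This is \eqref{eq:div} with $\sigma_0=1-\theta$, and $\theta=\theta_n$ is always admissible. In particular, different monomials give distinct $L$-functions, so no subsum vanishes identically by Theorem \ref{thm:main}. Hence Theorem \ref{thm:strips} applies.\qed

\subsection{Proof of Theorem \ref{thm:converse}}
After a real translation of $s$ we may assume that $\alpha<\alpha_1=\frac12$. Write $L(s)=\sum_na(n)n^{-s}$. We show that the zero density estimate itself forces (I) and (II).

\emph{Step 1: the coefficients of $L(s)$.} We claim that
\begin{equation}\label{eq:L2}
\sum_n|a(n)|^2n^{-2\sigma}<\infty\qquad\text{for every }\sigma>\alpha.
\end{equation}
Fix $\sigma>\alpha$ and $\delta>0$. There is $B>0$ such that
\[
S_X(t)=\sum_n\frac{a(n)e^{-n/X}}{n^{\sigma+it}}\ll X^B\qquad(X\ge1).
\]
Take $X=T^\rho$, where $\rho=\min(\frac12,\frac\kappa{4B})$. Suppose that $t\in[T,2T]$ is at distance more than $2\log^2T$ from the ordinate of every zero with real part greater than $\alpha$. Inequality \eqref{eq:right} holds for a suitable $C$, so Lemma \ref{lem:few} gives $L(\sigma+it+w)\ll T^\delta$ for $\re w\ge0$ and $|\im w|\le\log^2T$. In the formula
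\[
S_X(t)=\frac1{2\pi i}\int_{(c)}L(\sigma+it+w)\Gamma(w)X^w\,dw,\qquad c\text{ large},
\]
we move the part with $|\im w|\le\log^2T$ to the line $\re w=\delta$. By the exponential decay of $\Gamma(w)$ we obtain $S_X(t)\ll T^{2\delta}$.

The other $t\in[T,2T]$ have measure $O(T^{1-\kappa}\log^2T)$, and for them $|S_X(t)|^2\ll T^{\kappa/2}$. By the mean value theorem \cite{MV},
\[
\sum_{n\le X}\frac{|a(n)|^2}{n^{2\sigma}}\ll1+\frac1T\int_T^{2T}|S_X(t)|^2\,dt\ll X^{4\delta/\rho}.
\]
Since $\delta>0$ and $\sigma>\alpha$ are arbitrary and $\rho$ does not depend on $\delta$, this proves \eqref{eq:L2}.

\emph{Step 2: separation of the Euler products.} We group together those $F_j(s)$ which differ at only finitely many primes, and discard the groups whose total contribution is zero. This gives a finite set of primes $S$ and a representation
\begin{equation}\label{eq:QG}
L(s)=\sum_{j=1}^MQ_j(s)G_j(s),\qquad M\ge1.
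\end{equation}
Here each $Q_j(s)=\sum_m q_j(m)m^{-s}$ is non-zero and is supported on the integers composed of primes of $S$. Each $G_j(s)=\sum_n g_j(n)n^{-s}$ is one of the original Euler products with the factors at $S$ removed. Any two of the $G_j(s)$ differ at infinitely many primes. These properties are preserved if we enlarge $S$ and move the corresponding Euler factors into the $Q_j(s)$.

No non-empty sum of this shape vanishes identically. This is due to Kaczorowski, Molteni and Perelli \cite{KMP}, and we recall the argument. A shortest vanishing sum has at least two terms. Choose $p\notin S$ and $k$ with $g_1(p^k)\ne g_2(p^k)$, and let $G_j^*(s)$ be $G_j(s)$ without its factor at $p$. The terms with $p\nmid n$ give $\sum_jQ_jG_j^*=0$, and those with $p^k\,\|\,n$ give $\sum_jg_j(p^k)Q_jG_j^*=0$. Eliminating $j=1$ yields a shorter non-empty vanishing sum, which is a contradiction.

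In particular the $G_j(s)$ are linearly independent over $\C$, and so are the products $Q_j(s)G_j(s)$. The independence of these products is detected by finitely many of their coefficients. So after enlarging $S$ we may assume that the $Q_j(s)$ are also linearly independent. If $m$ is composed of primes of $S$ and $n$ has no prime factor in $S$, then
\[
a(mn)=\sum_{j=1}^Mq_j(m)g_j(n).
\]
Choosing $m_1,\dots,m_M$ with $\det(q_j(m_i))\ne0$, we see that $g_j(n)$ is a fixed linear combination of the numbers $a(m_in)$. Hence \eqref{eq:L2} holds for the coefficients of each $G_j(s)$. By the symmetric argument it holds for those of each $Q_j(s)$.

\emph{Step 3: conclusion.} Fix $\alpha<\theta_0<\theta<\frac12$. By Step 2 we have $q_j(n),g_j(n)\ll n^{\theta_0}$. As $S$ is finite, it follows that $Q_j\in\cA$. Moreover, for all large $p$ we have $|G_{j,p}(s)-1|\le\frac12$ in $\sigma\ge\theta$, and then $b_{G_j}(p^k)\ll p^{k\theta}$ by Cauchy's estimates. We move the finitely many remaining Euler factors, which belong to $\cA$, into the $Q_j(s)$. Now the $G_j(s)$ satisfy (I) and (II).

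If \eqref{eq:div} held for the $G_j(s)$ with $\sigma_0=\frac12$, then Theorem \ref{thm:strips} applied to \eqref{eq:QG} would give $N_L(\alpha;T,T)\gg T$, contrary to the hypothesis. Therefore every quotient $G_j/G_1$ belongs to $\cA$, and
\[
L(s)=P(s)G_1(s),\qquad P=\sum_{j=1}^MQ_j\,\frac{G_j}{G_1}\in\cA.
\]
Finally, suppose that $P(s_0)=0$ with $\re s_0>\frac12$. By Hurwitz's theorem, $P(s,\chi)$ has a zero near $s_0$ for all $\chi$ in a neighbourhood of $1\in\Omega$. So $L(s,\chi)=P(s,\chi)G_1(s,\chi)$ has such a zero with positive probability. Corollary \ref{cor:transfer} again gives $N_L(\alpha;T,T)\gg T$, a contradiction.\qed

\end{document}
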